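# The coloured Jones polynomial as a smooth invariant of closed surfaces in the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the cobordism maps of Khovanov homology to define a polynomial invariant of closed surfaces in $S^4$. It satisfies a knot surgery formula of Fintushel–Stern type, with a coloured Jones polynomial in place of the Alexander polynomial. For each knot $K$ we construct a closed, disconnected surface $L_K\subset S^4$. Its topological type depends only on the concordance class of $K$. Its smooth type determines the coloured Jones polynomial of $K$ and detects whether $K$ is knotted.

## 1. Introduction

Surfaces are smooth, and may be disconnected or nonorientable. Two surfaces in $S^4$ are *smoothly equivalent* if an orientation-preserving diffeomorphism of $S^4$ carries one to the other.

Following Lipshitz and Sarkar [LS], Nahm asks [Na, Question 1.8]:

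> Is it possible to define a mixed invariant from the Khovanov TQFT that distinguishes exotic closed surfaces in $S^4$?

### Previous results

Khovanov cobordism maps detect exotic surfaces with boundary. This is due to Hayden–Sundberg [HS] in the orientable case, and to Lipshitz–Sarkar [LS] and Nahm [Na] in the nonorientable case. Teng [Te] used these maps to detect exotic planes in $\mathbb R^4$.

The map of a closed orientable surface, however, depends only on the genera of its components [Ra, Ta, GL]. Ren and Zhan [RZ] showed that rim surgery does not change the map of an oriented surface in the 4-ball.

Gauge theory does detect exotic closed surfaces in $S^4$ [FKV, Mi]. Its knot surgery formulas see the Alexander polynomial of the knot [FS1, FS2, Fi]. Levine, Lidman and Piccirillo [LLP] went beyond the Alexander polynomial for certain closed 4-manifolds, using the Heegaard Floer homology of cross-sections.

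Skein lasagna modules detect exotic compact 4-manifolds [RW]. Recent preprints of OpenAI announce exotic 4-spheres detected by these modules [O1], and a smoothly knotted 2-sphere with group $\mathbb Z$ [O2]. I know these two preprints only at second hand (see [AP] for an account of the first), and nothing below uses them.

### Results

Let $O$ be the unknot. Let $J_K(q)$ be the Jones polynomial of $K$ coloured by the 3-dimensional representation of $\mathfrak{sl}_2$, normalised so that $J_O=1$.

**Theorem A.** *There are closed surfaces $L_K\subset S^4$, indexed by oriented knots $K$ and equal outside a fixed $S^1\times D^3$, with the following properties.*

1. *If $K$ and $K'$ are topologically concordant, then $L_K$ and $L_{K'}$ are topologically ambient isotopic.*
2. *If $L_K$ and $L_{K'}$ are smoothly equivalent, then $J_K=J_{K'}$.*
3. *If $L_K$ and $L_O$ are smoothly equivalent, then $K$ is the unknot.*

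Thus every nontrivial topologically slice knot gives an exotic copy of the single surface $L_O$.

For example, the Kinoshita–Terasaka knot is slice and has Alexander polynomial 1. It has $J\ne1$, because its degree three Vassiliev invariant is nonzero. Since $J$ is multiplicative under connected sum, its multiples give infinitely many smooth types in one topological isotopy class.

The surfaces are distinguished by an invariant $\mathcal J\in\mathbb Z[q^{\pm1}]$, defined up to units. It is defined for a closed surface with a *marking*: a choice of some components and a first cohomology class on them. We write $\doteq$ for equality up to $\pm q^k$.

**Theorem B.** *Tying a knot $K$ into a marked surface along a knotting tube (§3) multiplies $\mathcal J$ by $J_K$. For the surfaces of Theorem A,*
$$\mathcal J(L_K)\doteq J_K\cdot\mathcal J(L_O)\neq0 .$$

To define $\mathcal J$, we lift the marked components to a covering space of the complement of the others. We then unwrap the lift to a noncompact surface in $\mathbb R^4$ and take the limit of its Khovanov cobordism maps. The covers needed for nonvanishing come from the following general theorem.

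**Theorem C.** *Let $Z\subset S^4$ be a compact connected 4-dimensional submanifold with nonempty connected boundary, and let $P\subset\operatorname{int}Z$ be compact. Every neighbourhood of $\partial Z$ contains a closed surface $B$, disjoint from $P$, with the following property. There is a covering space $M\to S^4\setminus B$ and a lift of $P$ to $M$ such that every compact 4-dimensional submanifold of $M$ containing the lift embeds in $Z$. The embedding preserves orientation and agrees with the projection on the lift.*

*One can arrange that each component of $B$ is an unknotted sphere or has Euler characteristic less than $-6$.*

**Scope.** The existence of exotic closed surfaces in $S^4$ is not new. What is new is their detection by Khovanov cobordism maps, the Jones surgery formula, the detection of every nontrivial knot, and Theorem C.

This answers Nahm's question in the sense that the Khovanov TQFT does yield an invariant distinguishing exotic closed surfaces in $S^4$. The invariant is not of the Lipshitz–Sarkar "admissible cut" form. Our examples are disconnected and have a nonorientable component, and I do not settle the connected case.

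Theorem A(2) and Theorem B use no gauge theory or Floer theory. Theorem A(3) also uses a theorem of Grigsby and Ni [GN], whose proof is Floer-theoretic.

## 2. Khovanov homology

Coefficients are in $\mathbb F=\mathbb Z/2$. Links are unoriented, so the bigrading $(h,q)$ is defined up to an overall shift. Put $\delta=q+q^{-1}$. We use four known facts.

* **(K1)** A link cobordism in $I\times S^3$, orientable or not, induces a homogeneous map on $Kh$. These maps are functorial and invariant under isotopy rel boundary [BN1, MWW, LS, Na].
* **(K2)** The chain maps are local. A cobordism which is a product in one ball acts as the identity on the complex of the tangle in that ball [BN1].
* **(K3)** A cobordism with a standard $\mathbb{RP}^2$ as a connected summand induces zero [Na, §1]. Indeed, the summand acts on the one-term complex of a trivial arc with nonzero homological degree.
* **(K4)** A link concordance with only births and saddles induces an injection [LZ].

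The map in (K1) is also unchanged by diffeomorphisms of $I\times S^3$ rel boundary; compare [MWW]. To see this, isotope the diffeomorphism to fix a vertical arc. Compose it, if necessary, with a full rotation of the projection plane, which acts trivially on $Kh$. It can then be made to fix a neighbourhood of the arc. It is now supported in a 4-ball, which can be shrunk away from the surface.

### End homology

Let $\Sigma\subset\mathbb R^4$ be, outside some compact set, a properly embedded surface without boundary. Exhaust $\mathbb R^4$ by large smooth parametrised balls $D_n$ with boundaries transverse to $\Sigma$, and set
$$E(\Sigma)=\varinjlim_n Kh(\Sigma\cap\partial D_n).$$
Gradings are shifted so that the maps have degree zero.

Any two exhaustions can be interleaved after passing to subsequences. So the relatively bigraded space $E(\Sigma)$ is well defined, and it is invariant under orientation-preserving diffeomorphisms of $\mathbb R^4$. This is Teng's co-end Khovanov homology [Te], modelled on a construction of Gadgil [Ga].

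### Tangles

A *tangle* lies in $\beta=D^2\times[0,1]$, with two endpoints on top and two on the bottom. We use the following notation.

* $ST$ is the tangle $S$ stacked above $T$.
* $\mathbf 1$ is the pair of vertical strands, and $e$ is the other crossingless pair of arcs.
* $K^{(2)}$ is the 0-framed 2-cable of the knotted arc associated with $K$.

Let $[\![T]\!]$ be Bar-Natan's complex of dotted cobordisms. By delooping and Gaussian elimination [BN2], it is homotopy equivalent to a finite complex $\mathsf M(T)$ built from shifts of $\mathbf 1$ and $e$, in which no component of the differential is invertible. Every nonzero homogeneous morphism between these two objects, other than an identity, has negative degree. Hence
$$\text{the differential of }\mathsf M(T)\text{ strictly increases the }q\text{-shift.}\tag{2.1}$$

Let $\Theta(T)$ be the bigraded vector space with one generator for each copy of $\mathbf 1$ in $\mathsf M(T)$. It is the homology of $[\![T]\!]$ after $e$ and the dots on $\mathbf 1$ are set to zero. That is, $\Theta(T)$ is the sutured Khovanov homology of $T$ [GW]. Grigsby and Ni [GN] proved that $\dim\Theta(T)=1$ only if $T$ is a braid.

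In the Temperley–Lieb algebra, where $e^2=\delta e$, write the Euler characteristic of $[\![T]\!]$ as
$$[T]=\theta(T)\mathbf 1+\theta'(T)e.$$
Then $\chi(\Theta(T))=\theta(T)$. The Jones–Wenzl projector $p=\mathbf 1-e/\delta$ satisfies $pe=0$, so $p[T]=\theta(T)p$. Closing up gives $\theta(K^{(2)})\doteq J_K$.

### Types

The *type* of a nonzero finite-dimensional bigraded space $H$ is
$$\nu(H)=(\chi(H),\,w(H),\,r(H)).$$
Here $\chi$ is the graded Euler characteristic up to units, $w$ is the difference between the largest and smallest $q$-degrees, and $r$ is the dimension in the largest $q$-degree.

Multiply types by $(\chi,w,r)(\chi',w',r')=(\chi\chi',\,w+w',\,rr')$. Then $\nu(H\otimes H')=\nu(H)\nu(H')$. Put
$$\nu_K=\nu(\Theta(K^{(2)}))=(J_K,w_K,r_K).$$
Since $J_K(1)=1$, this type is defined, and multiplication by it is injective.

## 3. The invariant and the surgery formula

A *marked surface* $(F,A,\psi)$ consists of disjoint closed surfaces $F,A\subset S^4$ and a class $\psi\in H^1(F;\mathbb Z)$. Its underlying surface is $F\cup A$.

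A *lift* is a covering space $M\to S^4\setminus A$ together with a lift of the inclusion of $F$. We regard $F$ as a subset of $M$.

Let $C\subset M$ be a compact 4-dimensional submanifold containing $F$ in its interior. A *development* of $C$ consists of two maps.

* The first is a smooth map $f:C\to\mathbb R/\mathbb Z$ whose restriction to $F$ represents $\psi$. It defines a cover
$$\widetilde C=\{(x,t)\in C\times\mathbb R: f(x)=t \bmod 1\}.$$
* The second is an orientation-preserving smooth embedding $j:\widetilde C\to\mathbb R^4$. We require that $j$ send a sequence to infinity exactly when its $t$-coordinate tends to $+\infty$.

Let $\widetilde F\subset\widetilde C$ be the preimage of $F$. The *homology* of the development is $E(j(\widetilde F))$.

**Definition 3.1.** A type $\nu$ is *realised* if, for some lift, every such $C$ has a development whose homology is nonzero, finite-dimensional and of type $\nu$. Let $\mathcal R(F,A,\psi)$ be the set of realised types. Let $\mathcal J(F,A,\psi)$ be the greatest common divisor of their first entries, or $0$ if no type is realised.

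An orientation-preserving diffeomorphism of marked surfaces transports lifts and developments. So $\mathcal R$ and $\mathcal J$ are smooth invariants.

### Knotting tubes

Let $\sigma$ be the crossing with complex $[\![\sigma]\!]=(e\to\mathbf 1)$. Attaching a half-twisted band between the two strands gives a saddle cobordism $\mathbf 1\to\sigma$.

This cobordism induces the inclusion of the subcomplex $\mathbf 1$. Indeed, it is a Reidemeister I move followed by a saddle. The first map is the birth of a circle, and the second merges that circle into the other strand.

Put a *twist box* $\beta'=D^2\times[-1,0]$ below $\beta$. Let $\phi$ be the diffeomorphism of $\beta\cup\beta'$ that rotates the horizontal discs of $\beta'$ through one full turn. It is the identity on $\beta$ and near the bottom, and it takes the vertical strands of $\beta'$ to $\sigma^2$. Put
$$\tau(t,x)=(t+1,\phi(x)).$$

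In $[0,1]\times\beta'$, take the cobordism $\mathbf 1\to\sigma\to\sigma^2$ given by two half-twisted bands. Its $\tau$-translates form a surface $\widetilde G\subset\mathbb R\times\beta'$, whose slice at $t=n$ is $\sigma^{2n}$. For a tangle $T\subset\beta$, set
$$N=\big(\mathbb R\times(\beta\cup\beta')\big)/\tau\cong S^1\times D^3,\qquad G_T=\big((\mathbb R\times T)\cup\widetilde G\big)/\tau\subset N.$$

A *knotting tube* for $(F,A,\psi)$ is an orientation-preserving embedding $N\subset S^4\setminus A$ such that $F\cap N=G_{\mathbf 1}$ and $\psi|_{G_{\mathbf 1}}$ is the class of $t \bmod 1$.

Let $F_K$ be the result of replacing $G_{\mathbf 1}$ by $G_{K^{(2)}}$. This is a form of the knotting operation of [FKV, Fi]. The surface $F_K$ is naturally identified with $F$, and is homotopic to $F$ by a homotopy supported in $N$. We keep the name $\psi$ for its marking.

**Theorem 3.2.** *We have $\mathcal R(F_K,A,\psi)=\nu_K\cdot\mathcal R(F,A,\psi)$. In particular,*
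$$\mathcal J(F_K,A,\psi)\doteq J_K\cdot\mathcal J(F,A,\psi).$$

*Proof.* **Step 1: the two surfaces have the same developments.** Both $G_{\mathbf 1}$ and $G_{K^{(2)}}$ are connected, and their fundamental groups surject onto $\pi_1N$. So a lift of either $F$ or $F_K$ extends uniquely over $F\cup N=F_K\cup N$.

Developments restrict to smaller submanifolds. It therefore suffices to consider submanifolds $C$ containing $F\cup N$ in their interior. Because of the homotopy in $N$, the developments of such a $C$ are the same for $F$ and for $F_K$.

Fix one development. The preimage of $N$ in $\widetilde C$ is a single copy of $\mathbb R\times(\beta\cup\beta')$. For a tangle $T$, let $E(T)$ be the end homology of the surface obtained by putting $\mathbb R\times T$ into $\mathbb R\times\beta$. We shall prove:

> $E(\mathbf 1)$ is nonzero and finite-dimensional if and only if $E(K^{(2)})$ is. In that case $\nu(E(K^{(2)}))=\nu_K\,\nu(E(\mathbf 1))$.

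This implies the theorem, since multiplication by $\nu_K$ is injective.

**Step 2: $E$ is an exact functor of the tangle complex.** The embedding $j$ is proper on $[1,\infty)\times\beta$, and on a slightly thicker tube. Proper rays in $\mathbb R^4$ are unknotted, and their tubular neighbourhoods are unique [Go, Appendix]. After a diffeomorphism of $\mathbb R^4$ we may therefore assume that $j(t,x)=tx$ on this tube, with $\beta$ a standard ball in $S^3$.

Large round spheres now meet our surface in links $T\cup R_n$. The tangles $R_n\subset S^3\setminus\operatorname{int}\beta$, and the cobordisms between them, do not depend on $T$. By (K2),
$$E(T)=\varinjlim_n H\big([\![T]\!]\otimes[\![R_n]\!]\big).$$
This formula defines $E$ on all finite complexes in Bar-Natan's category. It is homotopy invariant. Since direct limits are exact, it takes mapping cones to long exact sequences.

**Step 3: $E(Se)=0$ for every tangle $S$.** The lower arc of $e$ caps off the two strands of $\beta'$. Each saddle of $\widetilde G$ is then a half-twisted band at the tip of a trivial arc, which is a standard $\mathbb{RP}^2$ summand. These summands lie in balls that go to infinity. By (K3), every element of the direct system eventually maps to zero.

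**Step 4: a spectral sequence.** By (2.1), the $q$-shift gives a finite filtration of $\mathsf M(T)$ by subcomplexes. Each filtration quotient has zero differential and consists of copies of $\mathbf 1$ and $e$ with a single $q$-shift. Stack $[\![S]\!]$ above it and apply $E$. By Step 3, we obtain a spectral sequence
$$E(S)\otimes\Theta(T)\ \Longrightarrow\ E(ST)\tag{3.1}$$
whose differentials preserve $q$.

Suppose both factors on the left are nonzero and finite-dimensional. In its largest $q$-degree, the first page lies in a single filtration level, so that part survives. The same holds in the smallest $q$-degree. The Euler characteristic is also preserved. Therefore
$$\nu(E(ST))=\nu(E(S))\,\nu(\Theta(T)).$$
Taking $S=\mathbf 1$ and $T=K^{(2)}$ proves one implication and the formula.

**Step 5: the converse.** Suppose $E(K^{(2)})$ is nonzero and finite-dimensional. Then $E(\mathbf 1)\neq0$ by (3.1).

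Let $-K$ be the reversed mirror image of $K$. Applying (3.1) with $S=K^{(2)}$ and $T=(-K)^{(2)}$ shows that $E((K\#{-K})^{(2)})$ is finite-dimensional.

The knot $K\#{-K}$ is ribbon. Doubling a ribbon concordance gives a tangle concordance $\mathbf 1\to(K\#{-K})^{(2)}$ with only births and saddles. By (K2) and (K4), it induces a termwise injective map of direct systems. So $E(\mathbf 1)$ embeds in a finite-dimensional space. ∎

## 4. Proof of Theorem C

We first build a cover branched over a 2-complex, using Davis's reflection trick [Da]. See [DHHRS] for another use of this trick in exotic topology. We then remove the singularities of the branch set.

We work with a smooth triangulation, in the PL category. In dimension four, locally flat PL surfaces can be smoothed. So can codimension-zero PL embeddings, relative to a compact set near which they are already smooth [Mu, Ce].

Let $Y=\partial Z$ and $Z'=\overline{S^4\setminus Z}$. Fix a thin bicollar of $Y$ which misses $P$ and lies in the given neighbourhood. All modifications of $S^4$ take place in this bicollar.

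**Step 1: reflection.** Triangulate $Y$ by a barycentric subdivision. This triangulation is flag, and its vertices have a proper colouring with four colours. Let $Y_i$ be the 3-cell dual to the vertex $i$, and let
$$W=\langle s_i\mid s_i^2=1,\ \ s_is_j=s_js_i\text{ for adjacent }i,j\rangle .$$

For $g\in W$, let $Z_g$ be a copy of $Z$ if $g$ has even length, and a copy of $Z'$ otherwise. Glue $Z_g$ to $Z_{gs_i}$ by the identity along $Y_i$. Call the result $\mathcal D$, and regard $P$ as a subset of $Z_1$.

The colouring defines a surjection $W\to(\mathbb Z/2)^4$. The same gluing, indexed by $(\mathbb Z/2)^4$, gives a compact space $X$.

At a point lying in exactly $k$ of the cells $Y_i$, there are $2^k$ chambers, fitting together like orthants. Thus $\mathcal D$ and $X$ are 4-manifolds, and $\mathcal D\to X$ is a covering. The inclusions of $Z$ and $Z'$ define an 8-fold branched covering $\rho:X\to S^4$. Its branch set is the 2-skeleton of the dual cell structure of $Y$.

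Order $W$ by nondecreasing length, and let $\mathcal D_n$ be the union of the first $n$ chambers. By [Da, §8], a new chamber $Z_g$ meets the earlier ones in the union of those $Y_i$ for which $gs_i$ is shorter than $g$. These vertices $i$ span a simplex, so the union is a 3-ball. Hence $\mathcal D_n$ is a boundary sum of $\mathcal D_{n-1}$ with $Z$ or $Z'$.

The new summand lies in $S^4$. Remove from $S^4$ a small open 4-ball resting on the attaching 3-ball from the other side. What remains is a 4-ball containing the summand, with the attaching 3-ball in its boundary. Therefore
$$\mathcal D_n\subset\mathcal D_{n-1}\,\natural\, D^4\cong\mathcal D_{n-1}.$$
By induction,
$$\text{each }\mathcal D_n\text{ embeds in }Z\text{, by the identity near }P.\tag{4.1}$$

**Step 2: reduction to isolated singularities.** A regular neighbourhood of the branch set has one handle $D^k\times D^{4-k}$ for each $k$-cell, where $k\le2$. Choose compatible product structures on these handles. Each component of the preimage of a handle is again a handle:

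* over a 2-handle there are four components, on each of which $\rho$ is $\mathrm{id}\times(z\mapsto z^2)$;
* over a 1-handle there are two components, each of degree 4;
* over a 0-handle there is one component, of degree 8.

We now change the map $\rho$ without changing the manifold $X$.

Over each 2-handle, compose $\rho$ on the four components with maps $\mathrm{id}\times h_a$, for $a=1,\dots,4$. Here the $h_a$ are homeomorphisms of $D^2$, fixed on the boundary, which move $0$ to four distinct points. The branch set in this handle becomes four parallel discs.

Now consider a component over a 1-handle. On $D^1\times S^2$, the new map is $\mathrm{id}\times b$, where $b:S^2\to S^2$ is a simple branched covering of degree 4. By the Lüroth–Clebsch theorem, such a covering is unique up to homeomorphisms of its source and target; see [BE].

One such covering is the boundary of the cover of $D^3$ branched over three trivial arcs with monodromies $(12)$, $(13)$ and $(14)$. The total space of that cover is a 3-ball. So $b$ extends to a covering $D^3\to D^3$ branched over arcs. Use the product of this extension with $D^1$ to redefine $\rho$. By general position, the arcs coming from the two components can be taken disjoint.

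Delete the open 0-handles from $S^4$, and the open balls above them from $X$. We obtain a map
$$\rho:X_\circ\to S^4_\circ$$
which is a covering away from a properly embedded, locally flat surface $B_\circ$.

Also delete several small balls centred on each component of $B_\circ$, together with the balls above them. We keep the same notation. We may now assume that every component of $B_\circ$ has boundary and has Euler characteristic at most $-4$.

**Step 3: doubling.** Doubling along the boundary gives a map $\widehat X\to\widehat S$. It is a covering away from the closed surface $\widehat B$, the double of $B_\circ$.

Let $\mathcal D_\circ\subset\mathcal D$ be the preimage of $X_\circ$. It is the complement of a locally finite family of open balls. Start with a root copy of $\mathcal D_\circ$. To each of its boundary spheres, attach a new mirror copy along the corresponding sphere. Repeat this at every free boundary sphere. The resulting tree of copies is a covering space $\mathcal T\to\widehat X$. Regard $P$ as a subset of the root.

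A compact subset of $\mathcal T$ lies in a finite connected sum of copies of $\pm\mathcal D_n$, for some $n$. By (4.1), each summand embeds in $S^4$. Replace each summand other than the root by $S^4$, working inwards from the leaves of the tree. This embeds the connected sum in the root copy of $\mathcal D_n$. Applying (4.1) once more,
$$\text{every compact subset of }\mathcal T\text{ embeds in }Z\text{, by the identity near }P.\tag{4.2}$$

**Step 4: return to $S^4$.** Suppose $k$ balls were deleted from $S^4$. Choose a 4-ball $\Delta$ in the bicollar containing all of them in its interior. Then $\widehat S$ is obtained from $S^4$ by replacing $\Delta$ with a punctured $\#^{k-1}(S^1\times S^3)$.

Choose the $k-1$ core circles of this piece to miss $\widehat B$, by general position. The complement of the core circle in $S^1\times S^3$ is $S^1\times\mathbb R^3$. This is also the complement of an unknotted sphere in $S^4$. Hence
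$$\widehat S\setminus\{\text{core circles}\}\ \cong\ S^4\setminus\{k-1\text{ unknotted spheres in }\Delta\},$$
by the identity outside $\Delta$.

Let $B$ be the union of these spheres with the image of $\widehat B$. Let $M\subset\mathcal T$ be the preimage of the complement of $\widehat B$ and the core circles. Then $M$ covers $S^4\setminus B$, and (4.2) gives the required embeddings. They preserve orientation, because they are restrictions of embeddings of connected manifolds that are the identity on an open set. Every component of $\widehat B$ has Euler characteristic at most $-8$. ∎

## 5. The examples

### Construction

Let $T_0$ be the $(3,-3)$ pretzel tangle: two vertical columns side by side, with $3$ and $-3$ half twists. It has an upper arc joining the two top endpoints and a lower arc joining the two bottom endpoints. We need two properties.

* **(a)** Capping the top and the bottom of $T_0$ gives the 2-component unlink. So capping only the top gives a trivial arc and a split unknotted circle.
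* **(b)** The coefficient $\alpha=\theta(T_0)$ is nonzero. Otherwise (a) would give $[T_0]\doteq e$, and the braid closure of $T_0$ would have the Jones polynomial of the unknot. But that closure is the square knot.

Draw a theta graph in the plane, with a top vertex, a bottom vertex and three vertical edges. Take the boundary of its planar neighbourhood. In the middle of each edge, replace the two strands by $T_0$. The result is a link $\Lambda\subset S^3$ with an upper component $\Lambda^+$ and a lower component $\Lambda^-$.

Let $Q$ be a 3-ball neighbourhood of the tripod above the three copies of $T_0$. It meets $\Lambda$ in three planar arcs. In leg $i$ of $Q$, choose a copy $\beta_i\cup\beta_i'$ of $\beta\cup\beta'$ occupying the full width of the leg.

Let $V\subset S^3$ be the handlebody formed from:

* the ball $Q$;
* neighbourhoods of the upper arcs of the three copies of $T_0$;
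* a neighbourhood of $\Lambda^-$;
* a 1-handle joining this last solid torus to the centre of $Q$.

Let $\phi:V\to V$ now denote the product of the full twists in the three boxes $\beta'_i$, and again put $\tau(t,x)=(t+1,\phi(x))$. Let $\widetilde F\subset\mathbb R\times V$ equal $\widetilde G$ in each $\mathbb R\times\beta_i'$, and equal $\mathbb R\times\Lambda$ elsewhere. Set
$$Z=(\mathbb R\times V)/\tau,\qquad F=\widetilde F/\tau,\qquad \psi=[t\bmod 1]\in H^1(F;\mathbb Z).$$
The surface $F$ has two components: a torus, and a nonorientable surface of Euler characteristic $-6$.

We embed $Z$ in $S^4$ using a *different* embedding of $V$. Each box $\beta_i'$ separates a solid torus from the rest of $V$. Embed $V$ in $\mathbb R^3$, preserving orientation, so that each of these three solid tori lies in its own round ball. Arrange that each ball is joined to the rest of $V$ only by the straight cylinder $\beta'_i$, pointing at its centre.

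Spinning the three balls about the axes of their cylinders gives embeddings $\iota_t:V\to\mathbb R^3$ with $\iota_{t+1}\circ\phi=\iota_t$. Then $(t,x)\mapsto(t\bmod 1,\iota_t(x))$ gives an embedding
$$Z\subset S^1\times\mathbb R^3=S^4\setminus U_0,$$
where $U_0$ is an unknotted sphere.

In a small ball away from $Z$, tie into $U_0$ Fox's 2-knot with Alexander module $\mathbb Z[t^{\pm1}]/(2t-1)$ [Fo]. Call the resulting sphere $U$. The class $\psi$ is linking number with $U$. The local knot will let us recover the sign of $\psi$ from the unoriented surface.

Apply Theorem C to $Z$ and $P=F$, choosing $B$ disjoint from $U$. The first leg of $Q$ gives a knotting tube for $F$. By enlarging $P$, we also keep $B$ disjoint from the compact set formed by a slightly thinner copy of $Z$ containing $F$. Equivalently, add an outer collar to $Z$ before applying the theorem. We adopt this second description, so that $B$ misses $Z$, and we enlarge $V$ by the corresponding collar when we use the embeddings. Define
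$$A=B\cup U,\qquad L_K=F_K\cup A .$$

### Nonvanishing

**Proposition 5.1.** *The marked surface $(F,A,\psi)$ realises a type whose Euler characteristic is*
$$\alpha^3(\delta^2-1)(\delta^2-2)/\delta\neq0 .$$

*Proof.* Take the cover from Theorem C and delete the preimage of $U$. Every $C$ embeds in the collared $Z$, by the identity on $F$. Pull back $t\bmod1$ to $C$. Using the *original* embedding $V\subset S^3$, we obtain a development
$$\widetilde C\subset\mathbb R\times V\subset\mathbb R\times S^3\cong\mathbb R^4\setminus\{0\}.$$

Write $\Lambda(a_1,a_2,a_3)$ for $\Lambda$ with the tangle $a_i$ in the box $\beta_i'$. For every $C$, the homology of this development is
$$E=\varinjlim_n Kh\big(\Lambda(\sigma^{2n},\sigma^{2n},\sigma^{2n})\big).$$

We use the standard model for a twist region [Kh, §6.2], [Ro]. For $m\geq1$,
$$[\![\sigma^m]\!]\simeq\big(q^{-2m+1}e\xrightarrow{\,d\,}\cdots\xrightarrow{\,d\,}q^{-3}e\xrightarrow{\,d\,}q^{-1}e\longrightarrow\mathbf 1\big).\tag{5.1}$$
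Here $d$ is the sum of a dot on the upper arc of $e$ and a dot on the lower arc.

**$E$ is finite-dimensional.** This is the band-twisting phenomenon studied by Wang [Wa]; compare also Watson's limit invariant [Wat].

By (a), the lower arc of $e$ in $\Lambda(e,a_2,a_3)$ lies on a split unknotted component. The upper arc lies on another component. The action of dots on $Kh$ is a link invariant [HN]. So
$$Kh(\Lambda(e,a_2,a_3))\cong\mathbb F[x]/(x^2)\otimes H,\qquad d=x\otimes1+1\otimes y,$$
for some space $H$ and some operator $y$ with $y^2=0$. On this space, $\ker d=\operatorname{im}d$.

Consider the part of (5.1) made of copies of $e$, filtered by position. If $m\geq2$, the second page of its spectral sequence consists of one copy of $\ker d$ and one copy of $\operatorname{coker}d$. It follows that, for every $m\ge0$,
$$\dim Kh(\Lambda(\sigma^m,a_2,a_3))\le\dim Kh(\Lambda(\mathbf 1,a_2,a_3))+\dim Kh(\Lambda(e,a_2,a_3)).$$
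Apply this in each of the three legs. The terms of the direct system have uniformly bounded dimension, so $E$ is finite-dimensional.

**The Euler characteristic.** The saddle map $[\![\sigma^m]\!]\to[\![\sigma^{m+1}]\!]$ is the inclusion of a subcomplex. Its cone is a homological shift of $q^{-2m-1}e$. All the $q$-shifts in (5.1) are nonpositive. So in each fixed $q$-degree, the maps of the direct system are eventually isomorphisms.

In $\mathbb Z((q^{-1}))$ we have
$$\lim_{m\to\infty}[\sigma^m]=\mathbf 1-(q^{-1}-q^{-3}+\cdots)e=p.$$
Thus $\chi(E)$ is the bracket of the theta network with $p[T_0]=\alpha p$ on each edge.

Replacing zero, one, two or three edges of the planar network by $e$ gives 3, 2, 1 or 2 circles respectively. Hence
$$\chi(E)\doteq\alpha^3\left(\delta^3-3\frac{\delta^2}{\delta}+3\frac{\delta}{\delta^2}-\frac{\delta^2}{\delta^3}\right)=\alpha^3\,\frac{(\delta^2-1)(\delta^2-2)}{\delta}.$$
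This is nonzero by (b). ∎

Theorem 3.2 and Proposition 5.1 prove Theorem B.

## 6. Topological isotopy

We use an $s$-cobordism argument in the style of Kim [Ki]. The tripod was chosen to make the relevant fundamental group abelian.

Let $Z_0=(\mathbb R\times Q)/\tau$, and let $\mathcal E_K$ be the exterior of $F_K\cap Z_0$ in $Z_0$. Let $\eta$ be a loop around both strands of $\beta_1$.

**Lemma 6.1.** *The group $\pi=\pi_1\mathcal E_O$ is $\mathbb Z\times\mathbb Z/2$, and $\eta$ is trivial in it.*

*Proof.* Consider the infinite cyclic cover $(\mathbb R\times Q)\setminus\widetilde F$. The function $t$ has only saddles on $\widetilde F$. So the fundamental group is generated by that of the slice $t=0$. That is, it is generated by the Wirtinger meridians $m_1,m_2,m_3$ of the three planar arcs. Orient these arcs as the boundary of the planar tripod.

Each pair of arcs runs antiparallel through one leg. The first saddle in that leg is a half-twisted band between them. It imposes the relation $m_i=m_j^{-1}$. The three legs together give
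$$m_1=m_2^{-1}=m_3=m_1^{-1}.$$
So all three meridians equal one element $m$, and $m^2=1$. This element is nontrivial, since it links $F$ once modulo 2.

Thus $\pi$ is an extension of $\mathbb Z$ by $\mathbb Z/2$, and so it is $\mathbb Z\times\mathbb Z/2$. Finally, $\eta=m_im_j^{-1}=1$. ∎

*Proof of Theorem A(1).* Let $c\subset\beta_1$ be a thinner vertical cylinder containing the two strands. Then $X_O=\overline{\beta_1\setminus c}$ is the exterior of the unknot, with meridian $\eta$.

Replace $X_O$ by the exterior $X_K$ of $K$, matching meridians and Seifert longitudes. This produces $(\beta_1,K^{(2)})$ rel boundary. Hence
$$\mathcal E_K=\mathcal E'\cup(S^1\times X_K).$$
The gluing is along $S^1$ times a meridional annulus in $\partial X_K$. The piece $\mathcal E'$ does not depend on $K$, and it is a deformation retract of $\mathcal E_O$.

Let $\mathcal C$ be a locally flat concordance from $K$ to $K'$. It has a normal bundle [FQ, §9.3]. Its exterior $X_{\mathcal C}$ is an integral homology cobordism from $X_K$ to $X_{K'}$, and is a product along the side boundary. The group $\pi_1X_{\mathcal C}$ is normally generated by the meridian. Form
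$$\mathcal W=(\mathcal E'\times I)\cup(S^1\times X_{\mathcal C}).$$
This is a cobordism rel boundary from $\mathcal E_K$ to $\mathcal E_{K'}$.

By Lemma 6.1, the meridian $\eta$ is trivial in $\pi_1\mathcal E'$. Van Kampen's theorem then shows that $\mathcal E_K$, $\mathcal E_{K'}$ and $\mathcal W$ all have fundamental group $\pi$, and that $\pi_1X_{\mathcal C}$ maps trivially to $\pi$.

So on $S^1\times X_{\mathcal C}$, the coefficient system $\mathbb Z\pi$ is pulled back from $S^1$. Excision and the Künneth formula give
$$H_*(\mathcal W,\mathcal E_K;\mathbb Z\pi)=H_*\big(S^1\times(X_{\mathcal C},X_K);\mathbb Z\pi\big)=0.$$
The same holds for $K'$. Thus $\mathcal W$ is an $h$-cobordism. It is an $s$-cobordism, because $\mathrm{Wh}(\mathbb Z\times\mathbb Z/2)=0$.

A compact 5-dimensional $s$-cobordism rel boundary with finitely generated abelian fundamental group is topologically a product [FQ, Theorem 7.1A]. We obtain a homeomorphism $\mathcal E_K\to\mathcal E_{K'}$ which is the natural identification on the boundary.

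Extend it over the tubular neighbourhoods of the surfaces, and by the identity outside $Z_0$. The resulting homeomorphism of $S^4$ carries $L_K$ to $L_{K'}$. It is the identity on a ball, so it is isotopic to the identity by the Alexander trick. ∎

## 7. Smooth inequivalence

*Proof of Theorem A(2) and A(3).* Suppose an orientation-preserving diffeomorphism carries $L_K$ to $L_{K'}$. We first show that it respects the markings.

The components of $F_K$ are exactly the components of $L_K$ with Euler characteristic $0$ or $-6$. So $F_K$ is sent to $F_{K'}$, and $A$ is sent to $A$.

The component $U$ is the only knotted sphere, so it is preserved. Its Alexander module $\mathbb Z[t^{\pm1}]/(2t-1)$ is not isomorphic to the module obtained by replacing $t$ with $t^{-1}$. Hence the diffeomorphism acts as the identity on $H^1(S^4\setminus U)$. It therefore preserves $\psi$.

Put $\mathcal R=\mathcal R(F,A,\psi)$. By Theorem 3.2,
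$$\nu_K\cdot\mathcal R=\nu_{K'}\cdot\mathcal R.\tag{7.1}$$
By Proposition 5.1, $\mathcal R$ is nonempty and $\mathcal J(F,A,\psi)\ne0$.

Taking greatest common divisors of the first entries in (7.1) gives $J_K\doteq J_{K'}$. Both polynomials have value 1 and derivative 0 at $q=1$, so they are equal. This proves (2).

Taking minima of the second and third entries in (7.1) gives $w_K=w_{K'}$ and $r_K=r_{K'}$. If $K'=O$, then $w_K=0$ and $r_K=1$. So $\Theta(K^{(2)})$ is one-dimensional. By Grigsby–Ni, $K^{(2)}$ is a braid. Its strands are therefore unknotted, and $K=O$. This proves (3). ∎

## References

[AP] A. Akhmedov, B. D. Park, *Homotopy four-spheres, projective planes, and circle surgery*, arXiv:2612.08655.

[BE] I. Berstein, A. Edmonds, *On the construction of branched coverings of low-dimensional manifolds*, Trans. AMS 247 (1979).

[BN1] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).

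[BN2] D. Bar-Natan, *Fast Khovanov homology computations*, J. Knot Theory Ramifications 16 (2007).

[Ce] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53 (1968).

[Da] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983).

[DHHRS] M. Davis, K. Hayden, J. Huang, D. Ruberman, N. Sunukjian, *Exotic aspherical 4-manifolds*, preprint (2024).

[Fi] S. Finashin, *Knotting of algebraic curves in $\mathbb{CP}^2$*, Topology 41 (2002).

[FKV] S. Finashin, M. Kreck, O. Viro, *Non-diffeomorphic but homeomorphic knottings of surfaces in the 4-sphere*, Lecture Notes in Math. 1346 (1988).

[Fo] R. Fox, *A quick trip through knot theory*, in Topology of 3-Manifolds and Related Topics (1962).

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton (1990).

[FS1] R. Fintushel, R. Stern, *Surfaces in 4-manifolds*, Math. Res. Lett. 4 (1997).

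[FS2] R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[Ga] S. Gadgil, *Open manifolds, Ozsváth–Szabó invariants and exotic $\mathbb R^4$'s*, Expo. Math. 28 (2010).

[GL] O. Gujral, A. Levine, *Khovanov homology and cobordisms between split links*, J. Topol. 15 (2022).

[GN] J. E. Grigsby, Y. Ni, *Sutured Khovanov homology distinguishes braids from other tangles*, Math. Res. Lett. 21 (2014).

[Go] R. Gompf, *An infinite set of exotic $\mathbb R^4$'s*, J. Differential Geom. 21 (1985).

[GW] J. E. Grigsby, S. Wehrli, *On the colored Jones polynomial, sutured Floer homology, and knot Floer homology*, Adv. Math. 223 (2010).

[HN] M. Hedden, Y. Ni, *Khovanov module and the detection of unlinks*, Geom. Topol. 17 (2013).

[HS] K. Hayden, I. Sundberg, *Khovanov homology and exotic surfaces in the 4-ball*, J. Reine Angew. Math. 809 (2024).

[Kh] M. Khovanov, *A categorification of the Jones polynomial*, Duke Math. J. 101 (2000).

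[Ki] H. J. Kim, *Modifying surfaces in 4-manifolds by twist spinning*, Geom. Topol. 10 (2006).

[LLP] A. Levine, T. Lidman, L. Piccirillo, *New constructions and invariants of closed exotic 4-manifolds*, arXiv:2307.08130.

[LS] R. Lipshitz, S. Sarkar, *A mixed invariant of nonorientable surfaces in equivariant Khovanov homology*, Trans. AMS 375 (2022).

[LZ] A. Levine, I. Zemke, *Khovanov homology and ribbon concordances*, Bull. London Math. Soc. 51 (2019).

[Mi] J. Miyazawa, *A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots*, arXiv:2312.02041.

[Mu] J. Munkres, *Obstructions to the smoothing of piecewise-differentiable homeomorphisms*, Ann. of Math. 72 (1960).

[MWW] S. Morrison, K. Walker, P. Wedrich, *Invariants of 4-manifolds from Khovanov–Rozansky link homology*, Geom. Topol. 26 (2022).

[Na] G. Nahm, *Basepoints in Khovanov homology and nonorientable surfaces*, arXiv:2605.08457.

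[O1] OpenAI, *Exotic four-spheres detected by Khovanov homology*, preprint (2026).

[O2] OpenAI, *A smoothly knotted two-sphere with infinite cyclic knot group*, preprint (2026).

[Ra] J. Rasmussen, *Khovanov's invariant for closed surfaces*, arXiv:math/0502527.

[Ro] L. Rozansky, *An infinite torus braid yields a categorified Jones–Wenzl projector*, Fund. Math. 225 (2014).

[RW] Q. Ren, M. Willis, *Khovanov homology and exotic 4-manifolds*, arXiv:2402.10452.

[RZ] Q. Ren, F.-R. Zhan, *Insensitivity of Khovanov homology under rim surgery*, arXiv:2607.25302.

[Ta] K. Tanaka, *Khovanov–Jacobsson numbers and invariants of surface-knots derived from Bar-Natan's theory*, Proc. AMS 134 (2006).

[Te] Y. Teng, *End Khovanov homology and exotic Lagrangian planes*, arXiv:2510.01151.

[Wa] J. Wang, *The cosmetic crossing conjecture for split links*, Geom. Topol. 26 (2022).

[Wat] L. Watson, *Khovanov homology and the symmetry group of a knot*, Adv. Math. 313 (2017).
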